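\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Tv}{\operatorname{Tv}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\reg}{\operatorname{reg}}

\begin{document}

\title[Tverberg's theorem for $d$-Leray convexity spaces]{Tverberg's theorem for $d$-Leray convexity spaces and the Tverberg numbers of the integer lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

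\begin{abstract}
The Radon number of $\Z^m$ is the least $n$ such that any $n$ lattice points can be split into two parts whose convex hulls share a lattice point. Onn showed in 1991 that it is $\Omega(2^m)$ and $O(m2^m)$. The known bounds for partitions into $r$ parts also differ by a factor of about $m$.

We remove this factor by proving a Tverberg theorem for convexity spaces whose nerves are $d$-Leray, that is, have Stanley--Reisner rings of regularity at most $d$. If $r$ is a prime power, then any $r(d+1)$ points of such a space can be split into $r$ parts whose convex hulls meet. The number $r(d+1)$ is best possible. We also prove a colored version.

As an application, if $S\subseteq\R^m$ is closed and has Helly number $h$, then its $r$-th Tverberg number lies between $(r-1)h+1$ and $rh$ when $r$ is a prime power. In particular, the Radon number of $\Z^m$ is at most $2^{m+1}$, and the $r$-th Tverberg number of $\Z^m$ is $\Theta(r2^m)$ for all $r\geq 2$.
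\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a nonempty subset of $\R^m$ and let $r\geq 2$. The \emph{Tverberg number} $\Tv(S,r)$ is the least $n$ such that every sequence of $n$ points of $S$, with repetitions allowed, can be partitioned into $r$ parts whose convex hulls have a common point in $S$. The number $\Tv(S,2)$ is the \emph{Radon number} of $S$. Tverberg's theorem \cite{Tverberg} states that $\Tv(\R^m,r)=(r-1)(m+1)+1$. See \cite{BaranySoberon,DGMM} for surveys of its many variants.

The \emph{Helly number} $h(S)$ is the least positive integer $h$ with the following property: if every $h$ or fewer members of a finite family of convex sets have a common point in $S$, then the whole family has a common point in $S$. It is known exactly for the sets that arise in integer and mixed-integer programming. The case $b=0$ below is due to Doignon.

\begin{theorem}[Doignon \cite{Doignon}, Hoffman \cite{Hoffman}; see also \cite{AverkovWeismantel}]\label{thm:doignon}
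We have $h(\Z^a\times\R^b)=(b+1)2^a$. In particular, $h(\Z^m)=2^m$.
\end{theorem}

A standard construction, recalled in Lemma \ref{lem:lower}, gives $\Tv(S,r)\geq (r-1)h(S)+1$. For $S=\R^m$ this is an equality. For the integer lattice, the best general bounds that we know of are the following.

\begin{theorem}[Onn \cite{Onn}; De Loera, La Haye, Rolnick and Sober\'on \cite{DLRS}]\label{thm:known}
For $m\geq 2$ and $r\geq 2$,
\[
\tfrac54\cdot 2^m+1\leq \Tv(\Z^m,2)\leq m(2^m-1)+3
\qquad\text{and}\qquad
\Tv(\Z^m,r)\leq (r-1)m2^m+1 .
\]
\end{theorem}

More is known in low dimensions. Onn showed that $\Tv(\Z^2,2)=6$, and Bezdek and Blokhuis \cite{BezdekBlokhuis} showed that $\Tv(\Z^3,2)\leq 17$. De Loera, Hogan, Meunier and Mustafa \cite{DHMM} proved that $\Tv(\Z^2,r)=4r-3$ for $r\geq 3$ and that $\Tv(\Z^3,r)\leq 24r-31$. In general the upper and lower bounds differ by a factor of order $m$; this gap is discussed in \cite{BaranySoberon,DGMM,Eckhoff}.

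\begin{problem}\label{prob:lattice}
Determine the order of magnitude of $\Tv(\Z^m,2)$ and of $\Tv(\Z^m,r)$. Is the factor $m$ in the upper bounds of Theorem \ref{thm:known} necessary?
\end{problem}

The bound of \cite{DLRS} is obtained by first fixing a lattice point of large halfspace depth and then removing simplices that contain it, one at a time. Each removal may lower the depth by $m$, and this is the source of the extra factor. We answer Problem \ref{prob:lattice} by an argument that does not fix the common point in advance and uses only the homology of nerves. It is therefore natural to work in the following setting.

A \emph{convexity space} is a nonempty set $X$ together with a collection of subsets, called \emph{convex}, that contains $\emptyset$ and $X$ and is closed under intersections. The \emph{convex hull} $\conv(A)$ of $A\subseteq X$ is the smallest convex set containing $A$, and $\Tv(X,r)$ is defined as before. A set $S\subseteq \R^m$ is a convexity space whose convex sets are the sets $C\cap S$ with $C\subseteq\R^m$ convex.

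A finite simplicial complex $K$ is \emph{$d$-Leray} over a field $\Bbbk$ if $\tilde H_i(K[W];\Bbbk)=0$ for all $i\geq d$ and all induced subcomplexes $K[W]$. By Hochster's formula, this says that the Stanley--Reisner ring $\Bbbk[K]$ has regularity at most $d$.

\begin{definition}
A convexity space is \emph{$d$-Leray} over $\Bbbk$ if the nerve of every finite indexed family of its convex sets is $d$-Leray over $\Bbbk$.
\end{definition}

Several theorems on convex sets in $\R^d$ are known to depend only on the $d$-Leray property. Among them are the $(p,q)$-theorem, by Alon, Kalai, Matou\v{s}ek and Meshulam \cite{AKMM}, and the colorful Helly theorem, by Kalai and Meshulam \cite{KMcolorful}. For Tverberg's theorem, work on abstract convexity has centered on Eckhoff's partition conjecture \cite{Eckhoff}, which asserts that
\begin{equation}\label{eq:eckhoff}
\Tv(X,r)\leq (r-1)(\Tv(X,2)-1)+1 .
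\end{equation}
Bukh \cite{Bukh} disproved it. P\'alv\"olgyi \cite{Palvolgyi}, building on work of Holmsen and Lee \cite{HolmsenLee}, showed that $\Tv(X,r)$ is at most a constant times $r$, where the constant depends on the Radon number. That constant is too large to help with Problem \ref{prob:lattice}.

The earlier result closest to ours is a variant, due to Karasev, of the topological Tverberg theorem \cite{BSS,Ozaydin,Volovikov96}.

\begin{theorem}[Karasev \cite{Karasev}]\label{thm:karasev}
Let $r$ be a prime power. For every continuous map from a simplex with $r(d+1)$ vertices to a $d$-dimensional metric space, there are $r$ pairwise disjoint faces whose images have a common point.
\end{theorem}

A $d$-Leray convexity space does not come with a $d$-dimensional space to map into, and its nerves may have arbitrarily large dimension. Our main result shows that the count in Theorem \ref{thm:karasev} survives when the bound on dimension is replaced by a bound on regularity.

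\subsection{Main results}

Throughout, $d\geq 0$ and $r\geq 2$ are integers and $p$ is a prime.

\begin{theorem}\label{thm:main}
Let $r$ be a power of $p$, and let $X$ be a convexity space that is $d$-Leray over $\F_p$. Then
\[
\Tv(X,r)\leq r(d+1).
\]
Moreover, for all $d$ and $r$ there is a convexity space $X$ that is $d$-Leray over every field and satisfies $\Tv(X,r)\geq r(d+1)$.
\end{theorem}

The same proof gives an analogue of the colored Tverberg theorem of \v{Z}ivaljevi\'c and Vre\'cica \cite{ZV}.

\begin{theorem}\label{thm:colored}
Let $r$ be a power of $p$, and let $X$ be a convexity space that is $d$-Leray over $\F_p$. Given $d+1$ color classes, each consisting of $2r-1$ points of $X$, there are $r$ pairwise disjoint sets, each containing at most one point of each color, whose convex hulls have a common point.
\end{theorem}

To apply these results to subsets of $\R^m$, we show that for such spaces the Helly number determines the Leray number.

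\begin{theorem}\label{thm:leray}
Let $S\subseteq\R^m$ be a nonempty closed set with finite Helly number $h$. Then $S$ is $(h-1)$-Leray over every field.
\end{theorem}

Let $q(r)$ denote the smallest prime power that is at least $r$.

\begin{corollary}\label{cor:closed}
Let $S\subseteq\R^m$ be a nonempty closed set with finite Helly number $h$. Then
\[
(r-1)h+1\leq \Tv(S,r)\leq q(r)\,h\leq \tfrac65\,rh .
\]
In particular, $\Tv(S,r)\leq rh$ when $r$ is a prime power, and $\Tv(S,r)/r\to h$ as $r\to\infty$.
\end{corollary}

Together with Theorem \ref{thm:doignon}, this answers Problem \ref{prob:lattice}.

\begin{corollary}\label{cor:lattice}
The following hold.
\begin{itemize}
\item[(a)] $\tfrac54\cdot2^m+1\leq \Tv(\Z^m,2)\leq 2^{m+1}$ for $m\geq 2$.
\item[(b)] $(r-1)(b+1)2^a+1\leq \Tv(\Z^a\times\R^b,r)\leq q(r)(b+1)2^a$. In particular, $\Tv(\Z^m,r)=\Theta(r2^m)$, with absolute implied constants.
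\item[(c)] Eckhoff's inequality \eqref{eq:eckhoff} holds for $X=\Z^m$ whenever $m\geq 2$ and $r=5$ or $r\geq 7$.
\end{itemize}
\end{corollary}

The bounds are new already for $m=3$, where they give $\Tv(\Z^3,2)\leq 16$ and $\Tv(\Z^3,r)\leq 8q(r)$.

Two questions are left open. We do not determine $\Tv(\Z^m,r)$ exactly: for a prime power $r$, our upper and lower bounds differ by at most $2^m-1$. We also do not know whether the bound $r(d+1)$ of Theorem \ref{thm:main} holds when $r$ is not a prime power.

\section{Leray complexes and preliminary results}

All simplicial complexes are finite. We write $[n]=\{1,\dots,n\}$, and $2^V$ is the complex of all subsets of $V$. We distinguish the \emph{void} complex, which has no faces and whose reduced homology is zero in every degree, from the complex $\{\emptyset\}$, which has reduced homology in degree $-1$. Reduced homology is computed from the augmented chain complex, so the Mayer--Vietoris sequence is valid for these two complexes as well.

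\subsection{Nerves and intersections}

The \emph{nerve} of a family $(C_v)_{v\in V}$ of subsets of a nonempty set is the complex
\[
\Big\{\sigma\subseteq V \;\Big|\; \bigcap_{v\in\sigma}C_v\neq\emptyset\Big\},
\]
which always contains $\emptyset$. Its induced subcomplexes are the nerves of the subfamilies. To prove that a convexity space is $d$-Leray, it is therefore enough to show that $\tilde H_i$ vanishes for $i\geq d$ on every nerve.

We use the following special case of the nerve theorem.

\begin{theorem}[Dowker \cite{Dowker}]\label{thm:dowker}
The nerve of a finite family $(C_v)_{v\in V}$ of finite sets has the same reduced homology in nonnegative degrees as the complex $\bigcup_{v\in V}2^{C_v}$.
\end{theorem}

A complex on at most $r$ vertices has no reduced homology in degrees $r-1$ and above. This gives the next lemma.

\begin{lemma}\label{lem:subsets}
The nerve of a finite family of subsets of an $r$-element set is $(r-1)$-Leray over every field.
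\end{lemma}

The algebraic input to our proof is the subadditivity of regularity for squarefree monomial ideals: in a polynomial ring $R$, one has $\reg(R/(I_1+\dots+I_s))\leq \sum_j\reg(R/I_j)$. In topological terms it reads as follows.

\begin{theorem}[Kalai--Meshulam \cite{KMintersections}]\label{thm:KM}
Let $K_1,\dots,K_s$ be simplicial complexes on the same vertex set, and suppose that $K_j$ is $d_j$-Leray over $\Bbbk$ for each $j$. Then $K_1\cap\dots\cap K_s$ is $(d_1+\dots+d_s)$-Leray over $\Bbbk$.
\end{theorem}

\subsection{Group actions}

In this subsection $G=(\Z/p)^a$ with $a\geq 1$, and all coefficients are in $\F_p$. For a $G$-space $Y$, let $H^*_G(Y)=H^*(EG\times_G Y)$. The following is a consequence of the localization theorem; see \cite[Section III.3]{tomDieck}.

\begin{theorem}[Borel]\label{thm:borel}
Let $G$ act simplicially on a finite complex $Y$. If the natural map $H^*(BG)\to H^*_G(Y)$ is injective, then $G$ fixes a point of the geometric realization of $Y$.
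\end{theorem}

The next lemma is a known consequence of the properties of Volovikov's index \cite{Volovikov00}, which is also the tool behind Theorem \ref{thm:karasev}. We include a proof because our complex $Y$ is not a homology sphere and its dimension is not controlled.

\begin{lemma}\label{lem:fixed}
Let $N\geq 1$, let $G$ act simplicially on a finite complex $Y$, and let $Z\subseteq Y$ be an invariant subcomplex with at least one vertex. Suppose that
\[
\tilde H_i(Z)=0\ \text{ for } i\leq N-1
\qquad\text{and}\qquad
\tilde H_i(Y)=0\ \text{ for } i\geq N .
\]
Then some nonempty face of $Y$ is invariant under $G$.
\end{lemma}

\begin{proof}
The complex $Z$ is connected, so the component of $Y$ that contains it is invariant. Replacing $Y$ by this component, we may assume that $Y$ is connected.

Consider the Serre spectral sequence
\[
E_2^{s,t}(Y)=H^s(G;H^t(Y))\ \Longrightarrow\ H_G^{s+t}(Y),
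\]
and the corresponding one for $Z$. In both, the row $t=0$ of the $E_2$ page is $H^*(BG)$, and the differential $d_j$ that arrives in this row starts in row $j-1$.

For $Y$, the rows $t\geq N$ vanish. Hence $E_{N+1}^{s,0}(Y)=E_\infty^{s,0}(Y)$, and this is the image of $H^s(BG)$ in $H_G^s(Y)$. For $Z$, the rows $1\leq t\leq N-1$ vanish. Hence $E_{N+1}^{s,0}(Z)=H^s(BG)$. By naturality, the composition
\[
H^s(BG)\longrightarrow E_{N+1}^{s,0}(Y)\longrightarrow E_{N+1}^{s,0}(Z)=H^s(BG)
\]
is the identity. It follows that $H^*(BG)\to H^*_G(Y)$ is injective. By Theorem \ref{thm:borel}, $G$ has a fixed point. The face containing this point in its relative interior is invariant.
\end{proof}

\subsection{Deleted joins}

Let $\Sigma$ be a simplicial complex on $[n]$. Its \emph{$r$-fold deleted join} $\Sigma^{*r}_\Delta$ is the complex whose faces are the $r$-tuples of pairwise disjoint, possibly empty, faces of $\Sigma$, ordered by componentwise inclusion. The deleted join of a join is the join of the deleted joins. Also, the join of an $a$-connected complex and a $b$-connected complex is $(a+b+2)$-connected. See \cite{Matousek} for these facts.

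\begin{proposition}\label{prop:joins}
The following hold.
\begin{itemize}
\item[(a)] If $\Sigma=2^{[n]}$, then $\Sigma^{*r}_\Delta$ is $(n-2)$-connected.
\item[(b)] If $\Sigma$ is the join of $d+1$ sets, each consisting of $2r-1$ isolated vertices, then $\Sigma^{*r}_\Delta$ is $(r(d+1)-2)$-connected.
\end{itemize}
\end{proposition}

\begin{proof}
In (a), the deleted join is the join of $n$ sets of $r$ isolated vertices. In (b), it is the join of $d+1$ copies of the $r\times(2r-1)$ chessboard complex, which is $(r-2)$-connected \cite{BLVZ,ZV}.
\end{proof}

\section{Proofs of the main results}

\subsection{Proofs of Theorems \ref{thm:main} and \ref{thm:colored}}

Both upper bounds are special cases of the following statement. Its proof attaches one nerve to each of the $r$ parts, places all of these nerves on a common vertex set, and intersects them.

\begin{theorem}\label{thm:general}
Let $r$ be a power of $p$, let $X$ be a convexity space that is $d$-Leray over $\F_p$, and let $x_1,\dots,x_n\in X$. Let $\Sigma$ be a simplicial complex with vertex set $[n]$, where $n\geq 1$, such that
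\[
\tilde H_i(\Sigma^{*r}_\Delta;\F_p)=0\quad\text{for all } i\leq r(d+1)-2 .
\]
Then there are pairwise disjoint nonempty faces $A_1,\dots,A_r$ of $\Sigma$ such that the sets $\conv\{x_i\mid i\in A_j\}$, $1\leq j\leq r$, have a common point.
\end{theorem}

\begin{proof}
Write $r=p^a$, and index the parts by the elements of $G=(\Z/p)^a$. Put $N=r(d+1)-1$, so that $N\geq 1$.

Let $V$ be the set of nonempty faces of $\Sigma^{*r}_\Delta$. Thus an element of $V$ is a tuple $v=(A_g)_{g\in G}$ of pairwise disjoint faces of $\Sigma$, not all empty. For such a tuple, define
\[
\supp(v)=\{g\in G\mid A_g\neq\emptyset\}
\qquad\text{and}\qquad
C_g(v)=
\begin{cases}
\conv\{x_i\mid i\in A_g\} & \text{if } A_g\neq\emptyset,\\
X & \text{if } A_g=\emptyset .
\end{cases}
\]
For $g\in G$, let $K_g$ be the nerve of the family $(C_g(v))_{v\in V}$. Let $M$ be the nerve of the family $(\supp(v))_{v\in V}$. All of these complexes have vertex set $V$, and we set
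\[
Y=M\cap\bigcap_{g\in G}K_g .
\]

Each $K_g$ is $d$-Leray over $\F_p$ by hypothesis, and $M$ is $(r-1)$-Leray by Lemma \ref{lem:subsets}. By Theorem \ref{thm:KM}, $Y$ is $(rd+r-1)$-Leray over $\F_p$. In particular,
\begin{equation}\label{eq:Yvanish}
\tilde H_i(Y;\F_p)=0\quad\text{for } i\geq N .
\end{equation}

The group $G$ acts on $V$ by $u\cdot(A_g)_{g\in G}=(A_{g+u})_{g\in G}$. We have
\[
\supp(u\cdot v)=\supp(v)-u
\qquad\text{and}\qquad
C_g(u\cdot v)=C_{g+u}(v).
\]
The action therefore preserves $M$ and permutes the complexes $K_g$. Hence it preserves $Y$.

Let $Z$ be the complex of chains in the poset $V$. It is invariant under $G$, and we claim that $Z\subseteq Y$. Let $v_0<\dots<v_t$ be a chain. The nonempty set $\supp(v_0)$ is contained in every $\supp(v_j)$, so the chain is a face of $M$. Now fix $g\in G$. The $g$-th components of $v_0,\dots,v_t$ are nested. If they are all empty, then every $C_g(v_j)$ equals $X$. Otherwise, choose $i$ in the smallest nonempty component; then $x_i\in C_g(v_j)$ for every $j$. In either case the chain is a face of $K_g$, which proves the claim.

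The complex $Z$ is the barycentric subdivision of $\Sigma^{*r}_\Delta$. By hypothesis, $\tilde H_i(Z;\F_p)=0$ for $i\leq N-1$. Together with \eqref{eq:Yvanish} and Lemma \ref{lem:fixed}, this gives a nonempty invariant face $\tau$ of $Y$.

Choose $v=(A_g)_{g\in G}$ in $\tau$. Then $\tau$ contains $u\cdot v$ for every $u\in G$. Since $\tau\in M$, the translates $\supp(v)-u$ have a common element. This forces $\supp(v)=G$, so every $A_g$ is nonempty. Since $\tau\in K_0$, where $0$ is the identity of $G$, we obtain
\[
\emptyset\neq\bigcap_{u\in G}C_0(u\cdot v)=\bigcap_{u\in G}\conv\{x_i\mid i\in A_u\}.
\]
The faces $A_u$, $u\in G$, are as required.
\end{proof}

The example showing that the bound is sharp is a combinatorial version of the cone over a skeleton used in \cite{Karasev}.

\begin{proposition}\label{prop:sharp}
For all $d$ and $r$ there is a convexity space $X$ that is $d$-Leray over every field and satisfies $\Tv(X,r)\geq r(d+1)$.
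\end{proposition}

\begin{proof}
Let $n=r(d+1)-1$ and $X=[n]\cup\{o\}$, where $o$ is a new element. Call a subset of $X$ convex if it contains $o$ or has at most $d$ elements. These sets include $\emptyset$ and $X$ and are closed under intersections.

Let $(C_v)_{v\in V}$ be a finite family of convex sets. The union of the simplices $2^{C_v}$ with $o\in C_v$ is either void or a cone with apex $o$. Every other face of $\bigcup_v2^{C_v}$ has dimension at most $d-1$. Hence $\bigcup_v2^{C_v}$ has no reduced homology in degrees $d$ and above. By Theorem \ref{thm:dowker}, $X$ is $d$-Leray.

For $A\subseteq[n]$, the convex hull of $A$ is $A$ if $|A|\leq d$, and is $A\cup\{o\}$ otherwise. So the hulls of $r$ pairwise disjoint subsets of $[n]$ can meet only at $o$, and only if each of the subsets has at least $d+1$ elements. This is impossible, because $n<r(d+1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
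Let $n=r(d+1)$ and $\Sigma=2^{[n]}$. By Proposition \ref{prop:joins}(a), Theorem \ref{thm:general} applies to any $n$ points of $X$. It gives $r$ disjoint parts whose hulls meet, and any unused points may be added to one of the parts. The second assertion is Proposition \ref{prop:sharp}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:colored}]
Let $\Sigma$ be the join of the $d+1$ color classes, each regarded as a set of isolated vertices. Its faces are the sets with at most one point of each color. Apply Proposition \ref{prop:joins}(b) and Theorem \ref{thm:general}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:leray}}

We use a sweep in the manner of Wegner \cite{Wegner}. A single sweep is not enough, since the sets cannot be put in general position with respect to $S$ and many minimal faces may appear at the same point. We therefore sweep again inside each step, adding one auxiliary convex set each time. For discrete $S$, the resulting configurations of points and auxiliary sets play the role of Scarf's primitive sets \cite{Scarf}.

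Fix a nonempty closed set $S\subseteq\R^m$ with finite Helly number $h$, and fix any coefficient field.

\begin{lemma}\label{lem:sweep}
Let $k\geq 0$, let $z_1,\dots,z_k\in S$, and let $D_1,\dots,D_k$ and $(P_v)_{v\in V}$ be convex subsets of $\R^m$, with $V$ finite. Assume that
\begin{itemize}
\item[(i)] $z_a\in P_v$ for all $a\in[k]$ and $v\in V$;
\item[(ii)] $z_a\in D_b$ whenever $a\neq b$.
\end{itemize}
Write $D=D_1\cap\dots\cap D_k$ and $P_\sigma=\bigcap_{v\in\sigma}P_v$, where an empty intersection is $\R^m$, and let
\[
K=\{\sigma\subseteq V\mid S\cap D\cap P_\sigma\neq\emptyset\}.
\]
If $K\neq 2^V$, then $\tilde H_i(K)=0$ for all $i\geq h-k-1$.
\end{lemma}

\begin{proof}
We may assume that $K$ is not void, so that $S\cap D\neq\emptyset$. Let $Q=\conv\{z_1,\dots,z_k\}$. By (i), $Q$ is contained in every $P_v$. Since $K\neq 2^V$, it follows that
\begin{equation}\label{eq:disjoint}
S\cap D\cap Q=\emptyset .
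\end{equation}

Suppose that $k\geq h$, and consider the $k+1$ convex sets $D_1,\dots,D_k,Q$. Any $h$ of them omit at least one set. If they omit $Q$, then they contain $S\cap D\neq\emptyset$. If they omit $D_a$, then they contain $z_a$. By the definition of $h$, all $k+1$ sets have a common point in $S$, contrary to \eqref{eq:disjoint}. So for $k\geq h$ the complex $K$ must be void, and the lemma holds. We now let $k\leq h-1$ and argue by downward induction on $k$.

\smallskip
\noindent\emph{Reduction to compact sets.}
Choose a finite set $W\subseteq S$ that contains $z_1,\dots,z_k$ and a point of $S\cap D\cap P_\sigma$ for each $\sigma\in K$. Replace $D_a$ by $\conv(W\cap D_a)$ and $P_v$ by $\conv(W\cap P_v)$. This does not change $K$, and it preserves (i), (ii) and \eqref{eq:disjoint}. Put $B=\conv(W)$ and
\[
T_\sigma=S\cap B\cap D\cap P_\sigma .
\]
Since $S$ is closed, $T_\sigma$ is compact. It is nonempty exactly when $\sigma\in K$.

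\smallskip
\noindent\emph{The sweep order.}
Let $f(x)$ be the distance from $x$ to $Q$ if $k\geq1$, and let $f=0$ if $k=0$. The function $f$ is convex and continuous. Write $x\prec y$ if $(f(x),x)$ precedes $(f(y),y)$ in the lexicographic order on $\R^{m+1}$. This is a total order on $\R^m$, and every nonempty compact set has a least element.

Each set $\{x\mid x\prec y\}$ is convex. Indeed, let $x,x'\prec y$, and let $w$ lie in the open segment between $x$ and $x'$. Then $f(w)\leq f(y)$. If the inequality is strict, then $w\prec y$. Otherwise, convexity gives $f(x)=f(x')=f(y)$. In that case $x$ and $x'$ precede $y$ lexicographically, and hence so does $w$.

\smallskip
\noindent\emph{The filtration.}
Let $y_1\prec\dots\prec y_t$ be the distinct points that occur as $\min T_\sigma$ for some $\sigma\in K$. Let $K^{(0)}$ be the void complex, and for $1\leq j\leq t$ put
\[
K^{(j)}=\{\sigma\in K\mid \min T_\sigma\preceq y_j\}
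\qquad\text{and}\qquad
F_j=\{v\in V\mid y_j\in P_v\}.
\]
Then $K^{(t)}=K$. If $\sigma\subseteq F_j$, then $y_j\in T_\sigma$. Conversely, if $\min T_\sigma=y_j$, then $\sigma\subseteq F_j$. Therefore
\[
K^{(j)}=K^{(j-1)}\cup 2^{F_j}.
\]

Fix $j$, and set $z_{k+1}=y_j$ and $D_{k+1}=\{x\in B\mid x\prec y_j\}$. The set $D_{k+1}$ is convex, and
\[
L_j:=K^{(j-1)}\cap 2^{F_j}=\{\sigma\subseteq F_j\mid S\cap D\cap D_{k+1}\cap P_\sigma\neq\emptyset\}.
\]
We check that the lemma applies to $L_j$, with $k+1$ in place of $k$ and $F_j$ in place of $V$. Condition (i) holds by the definition of $F_j$. For (ii), note first that $z_{k+1}\in D_a$ for $a\leq k$. Also, if $k\geq 1$, then \eqref{eq:disjoint} gives $f(y_j)>0=f(z_a)$, so $z_a\in D_{k+1}$ for $a\leq k$. Finally, $L_j\neq 2^{F_j}$, because some $\sigma\subseteq F_j$ has $\min T_\sigma=y_j$. By induction,
\[
\tilde H_i(L_j)=0\quad\text{for } i\geq h-k-2 .
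\]

Now let $i\geq h-k-1$. Then $i\geq 0$, so $\tilde H_i(2^{F_j})=0$. The Mayer--Vietoris sequence gives an exact sequence
\[
\tilde H_i(K^{(j-1)})\longrightarrow \tilde H_i(K^{(j)})\longrightarrow \tilde H_{i-1}(L_j)=0 .
\]
Starting from the void complex $K^{(0)}$, we conclude that $\tilde H_i(K^{(j)})=0$ for every $j$. In particular, $\tilde H_i(K)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:leray}]
Let $K$ be the nerve of a finite family $(P_v\cap S)_{v\in V}$, where each $P_v\subseteq\R^m$ is convex. If $K=2^V$, then $\tilde H_i(K)=0$ for all $i\geq 0$. Otherwise, Lemma \ref{lem:sweep} with $k=0$ gives $\tilde H_i(K)=0$ for $i\geq h-1$. Since induced subcomplexes of nerves are nerves, $S$ is $(h-1)$-Leray.
\end{proof}

\subsection{Proofs of Corollaries \ref{cor:closed} and \ref{cor:lattice}}

We first recall the standard lower bound; see \cite{Eckhoff}.

\begin{lemma}\label{lem:lower}
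If $S\subseteq\R^m$ is nonempty and has finite Helly number $h$, then $\Tv(S,r)\geq (r-1)h+1$.
\end{lemma}

\begin{proof}
By the minimality of $h$, there are convex sets $C_1,\dots,C_h$ with no common point in $S$, together with points $x_i\in S\cap\bigcap_{j\neq i}C_j$ for $1\leq i\leq h$. Take $r-1$ copies of each $x_i$, and partition these points into $r$ parts. For each $i$, some part contains no copy of $x_i$, so its convex hull lies in $C_i$. The intersection of the $r$ hulls is thus contained in $C_1\cap\dots\cap C_h$, which misses $S$.
\end{proof}

\begin{lemma}\label{lem:primes}
We have $q(r)\leq\frac65r$ for all $r\geq2$. If $r=5$ or $r\geq 7$, then $q(r)\leq \frac54(r-1)$.
\end{lemma}

\begin{proof}
By a theorem of Nagura \cite{Nagura}, for every integer $n\geq25$ there is a prime strictly between $n$ and $\frac65n$. Taking $n=r-1$ proves both claims for $r\geq26$. Both are clear when $r$ is a prime power. The remaining values are
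\[
\begin{array}{c|cccccccccc}
r&6&10&12&14&15&18&20&21&22&24\\ \hline
q(r)&7&11&13&16&16&19&23&23&23&25
\end{array}
\]
and these satisfy the stated inequalities.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:closed}]
The lower bound is Lemma \ref{lem:lower}. By Theorem \ref{thm:leray}, $S$ is $(h-1)$-Leray over every field. Theorem \ref{thm:main} then gives $\Tv(S,q(r))\leq q(r)h$. Merging parts shows that $\Tv(S,r)\leq\Tv(S,q(r))$, and Lemma \ref{lem:primes} gives $q(r)h\leq\frac65rh$. The limit follows because $q(r)/r\to1$ by the prime number theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lattice}]
The set $\Z^a\times\R^b$ is closed, so (b) follows from Theorem \ref{thm:doignon} and Corollary \ref{cor:closed}. The upper bound in (a) is the case $a=m$, $b=0$, $r=2$ of (b), and the lower bound in (a) is Onn's bound from Theorem \ref{thm:known}. For (c), combining (b), Lemma \ref{lem:primes} and Onn's lower bound gives
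\[
\Tv(\Z^m,r)\leq q(r)2^m\leq (r-1)\cdot\tfrac54\cdot2^m\leq (r-1)(\Tv(\Z^m,2)-1). \qedhere
\]
\end{proof}

\end{document}
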